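# A classification of convex cocompact 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Islam and Zimmer found necessary conditions for the fundamental group of a closed irreducible orientable 3-manifold to have a convex cocompact representation into some $\mathrm{PGL}_d(\mathbb R)$. We give necessary and sufficient conditions, and we allow toroidal boundary. In particular, such a representation exists whenever all geometric pieces are hyperbolic. More generally, we determine which virtually compact special groups that are hyperbolic relative to virtually abelian subgroups have such a representation.

## 1. Introduction

Let $\Gamma$ be an infinite finitely generated group. A representation $\Gamma\to \mathrm{PGL}_d(\mathbb R)$ with finite kernel and discrete image is *convex cocompact* [DGK1] if it preserves a properly convex open set $\Omega$ whose convex core is nonempty and has compact quotient. The convex core is the convex hull in $\Omega$ of the accumulation points of all orbits in $\Omega$. We call $\Gamma$ *convex cocompact* if it has such a representation for some $d$.

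### Previous results

Islam and Zimmer [IZ, Theorem 1.3] proved that if a closed irreducible orientable 3-manifold has convex cocompact fundamental group, then either it has geometry $\mathbb R^3$ or $\mathbb H^2\times\mathbb R$, or all pieces of its geometric decomposition are hyperbolic. This extends Benoist's theorem on convex projective 3-manifolds [Be].

For non-geometric manifolds and for cusped hyperbolic manifolds, existence was known in special cases. Examples come from reflection groups [Be, DGKLM]. Ballas, Danciger and Lee [BDL] treated cusped manifolds that are infinitesimally projectively rigid relative to the boundary, and their doubles. Further gluings are possible when the boundary holonomies match [BDL, DGK2].

For word hyperbolic groups, Douba, Fléchelles, Weisman and Zhu [DFWZ] proved that the virtually compact special ones have Anosov representations. This implies that they are convex cocompact. To my knowledge, no such general existence theorem was known for groups containing $\mathbb Z^2$.

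### New results

**Theorem A.** *Let $M$ be a compact, connected, orientable, irreducible 3-manifold with empty or toroidal boundary and infinite fundamental group. Then $\pi_1M$ is convex cocompact if and only if one of the following holds.*

1. *Every piece of the geometric decomposition of $M$ is hyperbolic.*
2. *$M$ is closed with geometry $\mathbb H^2\times\mathbb R$, and $\pi_1M$ has nontrivial center.*
3. *$M$ is closed and Euclidean, and its holonomy group is neither $\mathbb Z/4$ nor $\mathbb Z/6$.*
4. *$M$ is $S^1\times D^2$, $T^2\times I$, or the orientable $I$-bundle over the Klein bottle.*

The main point is existence in case 1, with no assumption on the pieces or on the gluing maps. This case includes all finite-volume hyperbolic 3-manifolds. It follows from a general theorem.

Let $P$ be a group with a normal subgroup $P_0\cong\mathbb Z^n$ of finite index. Then $P$ acts by conjugation on $\mathrm{Hom}(P_0,\mathbb R)$. Call $P$ *simplicial* if this action preserves an $n$-dimensional simplex. Free abelian groups, virtually cyclic groups and the Klein bottle group are simplicial. The group $\mathbb Z^2\rtimes\{\pm1\}$ is not.

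**Theorem B.** *Let $\Gamma$ be an infinite, virtually compact special group that is hyperbolic relative to finitely many virtually abelian subgroups. Then $\Gamma$ is convex cocompact if and only if every peripheral subgroup is simplicial. In that case, if $\Gamma$ is not virtually abelian, the representation can be given by matrices in $\mathrm{GL}_d(\mathbb Z)$.*

Consequently, every group as in Theorem B has a convex cocompact subgroup of finite index. Also, every nontrivial limit group is convex cocompact, since limit groups are virtually compact special [Wi] and hyperbolic relative to free abelian subgroups [D].

We do not control $d$. The question of which 3-manifolds carry convex projective structures is not settled here.

### Method

We associate a reflection to each wall in $\Gamma$, as in [HW, DFWZ]. A cocompact cubulation has only $n$ families of parallel walls in each $n$-flat, whereas a simplex has $n+1$ vertices. We therefore add walls in prescribed directions. We then use a strongly nonsymmetric Cartan matrix to make $n+1$ directions dominate all others.

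Producing walls by Dehn filling, and the separation property in Proposition 5.4, are ideas used for 3-manifolds by Przytycki and Wise [PW]. The criterion in Section 3 is in the spirit of Weisman [We]. The uniqueness argument in Section 4 is Ancona's [An].

## 2. Conventions and quoted results

In Sections 2–6, $\Gamma$ is as in Theorem B, is not virtually abelian, and has simplicial peripheral subgroups. We discard the virtually cyclic peripheral subgroups, so the remaining ones have rank at least two. Fix a compact special normal subgroup $G$ of finite index. Fix a word metric $d$ on $\Gamma$, and put $|g|=d(1,g)$.

Let $\widehat\Gamma=\Gamma\cup\partial\Gamma$ be the closure of $\Gamma$ in the Gromov compactification of its cusped space [GM1]. Fix a metric $\hat d$ on $\widehat\Gamma$. Closures and diameters of subsets of $\Gamma$ refer to $\hat d$. We use the following facts.

**(F1)** [Bo, Hr] Every $p\in\partial\Gamma$ is conical or parabolic. If $p$ is conical, there are $g_k\in\Gamma$ and distinct $p',p''\in\partial\Gamma$ with $g_kp\to p'$ and $g_kx\to p''$ for all $x\in\widehat\Gamma\setminus\{p\}$. If $p$ is parabolic, its stabilizer $\Gamma_p$ is conjugate to a peripheral subgroup and acts properly and cocompactly on $\widehat\Gamma\setminus\{p\}$.

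For parabolic $p$, put $G_p=G\cap\Gamma_p$. This is a virtually abelian subgroup of a right-angled Artin group, so it is free abelian. Put $E_p=G_p\otimes\mathbb R$, with a $\Gamma_p$-invariant Euclidean norm.

**(F2)** For every $\varepsilon>0$ there is $r$ such that every word geodesic whose endpoints satisfy $\hat d\ge\varepsilon$ meets the $r$-ball about $1$. This is the Floyd map theorem together with Karlsson's lemma; see [Ge].

**(F3)** [Hr] A subgroup $H$ is relatively quasiconvex if and only if, for every $r$, the vertices of depth at most $r$ on cusped geodesics with endpoints in $H$ lie in finitely many $H$-orbits. Undistorted subgroups are relatively quasiconvex. For $H\le G$, the property is the same in $G$ and in $\Gamma$. In our setting relatively quasiconvex subgroups are finitely generated.

**(F4)** If $H,H'\le\Gamma$ are relatively quasiconvex, then $HH'$ is closed in the profinite topology. Indeed, fully relatively quasiconvex subgroups are separable [CDW, Theorem 5.8]. Since the peripheral subgroups are virtually abelian, all relatively quasiconvex subgroups are then separable [MMP], and [MM, Corollary 1.4] applies.

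**(F5)** Let $P_1,\dots,P_m$ represent the $G$-conjugacy classes of the groups $G_p$, and let $X$ be the cusped space of $G$. For subgroups $N_i\le P_i$ consider the filling $\theta:G\to\bar G=G/\langle\!\langle N_1,\dots,N_m\rangle\!\rangle$.

- There is $\delta$ such that, for all sufficiently long fillings, $P_i/N_i$ embeds in $\bar G$, and both $X$ and the cusped space $\bar X=\ker\theta\backslash X$ of $\bar G$ are $\delta$-hyperbolic. Given $L$, for all sufficiently long fillings, every nontrivial element of $\ker\theta$ moves every vertex of depth at most $L$ by more than $2L$. See [O] and [GM2, §2].
- There are finite-index subgroups $P_i^\circ\le P_i$ with the following property. If $N_i\le P_i^\circ$ and each $P_i/N_i$ is finite or virtually cyclic, then $\bar G$ is hyperbolic and virtually compact special. See [Wi, Theorem 15.6] and [PW, §4].

## 3. A criterion for convex cocompactness

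A representation of $\mathbb Z^n$ can be triangularized over $\mathbb C$. Its *weights* are the logarithms of the absolute values of the diagonal entries. We view them as linear forms on $\mathbb R^n$ and count them with multiplicity.

**Proposition 3.1.** *Let $\rho:\Gamma\to\mathrm{GL}(V)$ satisfy $|\det\rho|=1$ and the following conditions.*

- **(C1)** *$\|\rho(g)\|\to\infty$ as $g\to\infty$. There are $v\in V$, $\ell\in V^*$ and $c>0$ with $\ell(\rho(g)v)\ge c\|\rho(g)\|$ for all $g$.*
- **(C2)** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $\|\rho(g^{-1}h)\|\ge c_\varepsilon\|\rho(g^{-1})\|\,\|\rho(h)\|$ whenever $\hat d(g,h)\ge\varepsilon$.*
- **(C3)** *If $h_n$ tends to a conical point, every limit of $\rho(h_n)/\|\rho(h_n)\|$ has rank one.*
- **(C4)** *For every parabolic $p$, the convex hull of the weights of $\rho|_{G_p}$ is a simplex with $0$ in its interior. Its vertices have multiplicity one, and all other weights lie in its interior.*

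*Then the projectivization of $\rho$ is convex cocompact.*

*Proof.* By (C1), the projectivization has finite kernel and discrete image.

**The domain.** Let $\mathcal T$ be the closure of $\{\rho(g)/\|\rho(g)\|:g\in\Gamma\}$. For $p\in\widehat\Gamma$, let $\mathcal T_p^\pm$ be the set of limits of $\rho(g_n^{\pm1})/\|\rho(g_n^{\pm1})\|$ with $g_n\to p$. Choose a closed ball $B$ about $\ell$ such that $\beta(Uv)>0$ for all $\beta\in B$ and $U\in\mathcal T$. Put
$$\widetilde\Omega=\{z\in V:\ \beta(Uz)>0\text{ for all }\beta\in B,\ U\in\mathcal T\}.$$
This is an open, convex, invariant cone containing $v$. Its projectivization $\Omega$ is properly convex, because $B$ has interior. Conditions (C1) and (C2) give
$$\beta(UTv)>0\qquad(\beta\in B,\ U\in\mathcal T_q^-,\ T\in\mathcal T_p^+,\ q\ne p).\tag{3.1}$$
The weak inequality holds also when $q=p$.

Let $\mathcal C$ be the convex cone generated by the vectors $Tv$, for $T\in\mathcal T_p^+$ and $p\in\partial\Gamma$. These vectors form a compact set on which $\ell>0$. So $\mathcal C$ is closed, and it is clearly invariant.

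**Parabolic points.** Let $p$ be parabolic, and let $\omega_0,\dots,\omega_n$ be the vertices in (C4). They correspond to real eigenlines, with rank-one spectral projections $\Pi_j$. The subgroup $P=2G_p$ acts on these lines by positive scalars. Every other weight $\omega$ satisfies $\omega(x)\le\max_j\omega_j(x)-\varepsilon\|x\|$ for a fixed $\varepsilon>0$. Hence every limit of $\rho(x)/\|\rho(x)\|$, as $x\to\infty$ in $P$, is a nonnegative combination of the $\Pi_j$. A positive multiple of each $\Pi_j$ occurs as such a limit.

Thus $\xi_j=\Pi_jv$ lies in $\mathcal C$ and $\ell(\xi_j)>0$. Moreover $\Pi_j$ maps the closure of $\widetilde\Omega$ into $\mathbb R_{\ge0}\xi_j$, since $\ell\circ\Pi_j>0$ on $\widetilde\Omega$.

If $g_k\to p$, write $g_k=x_kh_k$ with $x_k\in P$ and $h_k$ in a compact set missing $p$. Then $x_k^{\pm1}\to p$. Apply (C2) to the pairs $(x_k^{-1},h_k)$ and $(h_k,x_k^{-1})$. It follows that every $T\in\mathcal T_p^+$ has the form $(\sum t_j\Pi_j)T'$, and every $U\in\mathcal T_p^-$ has the form $U'(\sum s_j\Pi_j)$, with $T',U'\in\mathcal T$ and $s_j,t_j\ge0$. Therefore
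$$T\widetilde\Omega\subset\sum_j\mathbb R_{\ge0}\,\xi_j,\qquad Uv=\sum_jU\xi_j.\tag{3.2}$$

**The core.** The accumulation points of orbits in $\Omega$ are the points $[Tz]$, with $z\in\widetilde\Omega$, $T\in\mathcal T_p^+$ and $p\in\partial\Gamma$. They lie in $\mathbb P(\mathcal C)$ by (C3) and (3.2). So the convex core is $\mathbb P(\mathcal C)\cap\Omega$. It is nonempty by (3.1).

For $z\in\widetilde\Omega$ we have $\|\rho(g)z\|\to\infty$. Hence every orbit in the core meets the projectivization of the compact set
$$\mathcal D=\{z\in\mathcal C:\ \|z\|=1\text{ and }\|\rho(g)z\|\ge1\text{ for all }g\}.$$
It remains to show that $\mathcal D\subset\widetilde\Omega$. Write $z\in\mathcal D$ as a positive combination of vectors $T_iv$ with $T_i\in\mathcal T_{p_i}^+$. If two of the $p_i$ differ, then $z\in\widetilde\Omega$ by (3.1). So suppose they all equal $p$.

Suppose $p$ is conical, and take $g_k$ as in (F1). There is $\varepsilon>0$ such that, if $h_n\to p$, then $\hat d(g_k,g_kh_n)\ge\varepsilon$ for $k$ large and then $n$ large. By (C2),
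$$\|\rho(g_k)T_i\|\le c_\varepsilon^{-1}\|\rho(g_k^{-1})\|^{-1}\to0.$$
This contradicts $z\in\mathcal D$.

So $p$ is parabolic, and $z=\sum t_j\xi_j$ with $t_j\ge0$. If some $t_j=0$, choose $x\in P$ with $\omega_i(x)<0$ for all $i\ne j$. Then $\rho(x^k)z\to0$, again a contradiction. Hence all $t_j>0$. Now $\beta(Uz)>0$ follows from (3.2) if $U\in\mathcal T_p^-$, and from (3.1) otherwise. ∎

## 4. Products of reflections

Let $S$ be a finite set. Let $(a_{st})_{s,t\in S}$ be an integer matrix with $a_{ss}=-2$ such that, for $s\neq t$, either $a_{st}=a_{ts}=0$ or $a_{st},a_{ts}\ge3$.

Let $V$ have orthonormal basis $\{e_s\}_{s\in S}\cup\{v\}$, and let $\ell$ be the sum of the coordinates. Define linear forms and reflections by
$$\alpha_s(e_t)=a_{st},\qquad\alpha_s(v)=1,\qquad r_s(z)=z+\alpha_s(z)e_s.$$
Each $r_s$ is an involution, and $r_s$ commutes with $r_t$ when $a_{st}=0$.

In a poset, write $i\lessdot j$ if $i\prec j$ with nothing in between. A *heap* is a finite poset $I$ with labels $s_i\in S$ such that $a_{s_is_j}=0$ for incomparable $i,j$, and $a_{s_is_j}\ge3$ for $i\lessdot j$. Antichains in a heap have at most $|S|$ elements. Order-convex subsets of heaps are heaps. Let $M_I$ be the product of the $r_{s_i}$, from left to right, in any linear order extending $\prec$. It does not depend on this order.

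An *$N$-cut* is a partition $I=I^-\sqcup F\sqcup I^+$ in which $I^-$ is an initial segment, $I^+$ is a final segment, $|F|\le N$, and every element of $I^-$ precedes every element of $I^+$.

**Proposition 4.1.** *The following hold, with positive constants depending only on the matrix and on $N$.*

1. *$\ell(M_Iv)\ge c\|M_I\|$ and $\ell(M_Iv)\ge|I|$.*
2. *For an $N$-cut, $\|M_I\|\ge c\|M_{I^-}\|\,\|M_{I^+}\|$.*
3. *If $i_0\prec\dots\prec i_k$ and each consecutive pair has matrix entry $\tau\ge3$, then $\|M_I\|\ge c(\tau-2)^k$.*
4. *Let $I_n$ be heaps. Suppose that for every $k$ there is $k'$ such that, for all large $n$, $I_n$ has an $N$-cut with $k\le|I_n^-|\le k'$. Then every limit $T$ of $M_{I_n}/\|M_{I_n}\|$ has rank one.*

*Proof.* Write $e_i=e_{s_i}$ and $\alpha_i=\alpha_{s_i}$. Put $a(i,j)=a_{s_is_j}$ if $i\prec j$, and $a(i,j)=0$ otherwise. Expanding the product gives
$$M_Iz=z+\sum_{i_1\prec\dots\prec i_k}a(i_1,i_2)\cdots a(i_{k-1},i_k)\,\alpha_{i_k}(z)\,e_{i_1}.\tag{4.1}$$

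We first remove the negative terms. Let $\chi(i,j)$ be $1$ if $i\lessdot j$ and $0$ otherwise. Define an $I\times I$ matrix by $b=a+a\chi-\chi$. If $i\lessdot j$, then $b(i,j)\ge2$. For any other pair $i\prec j$,
$$b(i,j)=a(i,j)+\sum_{i\prec l\lessdot j}a(i,l).$$
The indices $l$ form a nonempty antichain, and their labels differ from one another and from $s_j$. So at most one term is negative, and it equals $-2$. If $s_j=s_i$, every $a(i,l)$ is at least $3$. If some $s_l=s_i$, then $a(i,j)\ge3$. Thus $0\le b\le b_0$ for a constant $b_0$, and $b(i,j)\ge a(i,j)-2$.

Put $\mathcal G=(1-b)^{-1}=\sum_{k\geq 0} b^k$. Since $(1-a)(1+\chi)=1-b$, formula (4.1) becomes
$$M_Iz=z+\sum_{i,j}\mathcal G(i,j)\,\alpha_j(z)\,\hat e_i,\qquad \hat e_i=e_i+\sum_{l\lessdot i}e_l.\tag{4.2}$$
This gives assertion 1, and also $\|M_I\|\asymp1+\sum\mathcal G(i,j)$.

The number $\mathcal G(i,j)$ depends only on the interval between $i$ and $j$. We have $\mathcal G(i,k)\ge\mathcal G(i,j)\mathcal G(j,k)$, and $\mathcal G(i,j)\ge2$ for $i\prec j$. We also use the following observation:

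$(*)$ If $f\ge0$ and $f(i)\ge2f(j)$ whenever $i\prec j$, then $\sum f\le2|S|\max f$.

Indeed, the elements at which $f$ lies in a given interval $(t/2,t]$ form an antichain. The same holds for the reversed order, and on any subset of a heap. Applying $(*)$ in each variable gives $\|M_I\|\asymp\max\mathcal G(i,j)$ for nonempty $I$. Assertions 2 and 3 follow.

For assertion 4, define the level of an element as the greatest length of a chain of its predecessors. Number the elements of $I_n$ by $1,2,\dots$ in order of nondecreasing level. Element $j$ then has level at least $j/|S|-1$. Pass to a subsequence such that, for each $j$, the labelled poset on the first $j$ elements stabilizes. We obtain a labelled poset on $\mathbb N$, with limiting $b$, $\mathcal G$ and $\hat e_i$. It has $N$-cuts with $I^-$ finite and arbitrarily large, because an initial segment of bounded size involves only bounded indices.

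Fix $z$ in the nonempty open cone where all $\alpha_s$ are positive. Put
$$u_n(i)=\|M_{I_n}\|^{-1}\sum_{j\in I_n}\mathcal G(i,j)\alpha_j(z).$$
Then $0\le u_n(i)\le C_z2^{-i/|S|}$. By dominated convergence, a subsequential limit $u$ satisfies
$$u=bu,\qquad Tz=\sum_iu(i)\hat e_i.$$
It therefore suffices to show that any two nonnegative summable solutions of $u=bu$ are proportional.

Let $\mathcal E$ be the set of elements with infinitely many successors. Every solution vanishes outside $\mathcal E$, by induction on the number of successors. A given $i\in\mathcal E$ lies in $I^-$ for every cut with $|I^-|$ large. Indeed, $N+1$ fixed successors of $i$ then lie outside $I^+$, so one of them lies in $I^-$.

For $i\in I^-$ we claim that
$$u(i)\asymp\max_{j\in I^-}\mathcal G(i,j)\cdot\max_{k\in I^+}u(k),\tag{4.3}$$
with constants independent of $u$, $i$ and the cut. The lower bound follows from $u(i)\ge\mathcal G(i,j)u(j)\ge\mathcal G(i,j)u(k)$. For the upper bound, iterate $u=bu$ until $I^+$ is reached:
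$$u(i)=\sum_{j\in I^-\cup F}\mathcal G(i,j)\sum_{k\in I^+}b(j,k)u(k).$$
For $j\in F$ we have $\mathcal G(i,j)\le b_0\sum_{l\prec j}\mathcal G(i,l)$. Adding the elements of $F$ in increasing order shows that the sum of $\mathcal G(i,\cdot)$ over $I^-\cup F$ is at most $(1+b_0)^N$ times its sum over $I^-$. Now $(*)$ gives (4.3).

By (4.3), a nonzero solution $u'$ is positive on $\mathcal E$, and every solution $u$ satisfies
$$\sup_{\mathcal E}u/u'\le C\inf_{\mathcal E}u/u'.$$
Apply this to the nonnegative solution $u-tu'$, where $t=\inf_{\mathcal E}u/u'$. We obtain $u=tu'$. ∎

## 5. Walls

### 5.1. Wall systems

The *frontier* $\operatorname{Fr}W$ of a partition $W=\{\mathfrak h,\mathfrak h^*\}$ of the vertices of a graph is the set of endpoints of edges joining the two sides. A *wall* is a partition of $\Gamma$ into two nonempty sets whose stabilizer is relatively quasiconvex and has finitely many orbits on the frontier. It suffices that some subgroup of the stabilizer have these two properties, since such a subgroup has finite index. The sides of a wall are *half-spaces*.

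A *wall system* is a finite union of $\Gamma$-orbits of walls. In a wall system, each element of $\Gamma$ lies in finitely many frontiers. So finitely many walls separate any two elements. The *distance* between two walls is the word distance between their frontiers. Pairs of walls at bounded distance form finitely many $\Gamma$-orbits.

Write $\mathfrak h\prec\mathfrak k$ if $\mathfrak h\supsetneq\mathfrak k$. Two walls *cross* if all four intersections of their sides are nonempty. For two distinct walls that do not cross, exactly one of these intersections is empty.

**Lemma 5.1.** *Let $\varepsilon>0$. For all but finitely many walls of a wall system, the union of the frontier and the side not containing $1$ has diameter less than $\varepsilon$.*

*Proof.* Let $H$ be the stabilizer of a wall $W$. If two points of $gH$ are at $\hat d$-distance at least $\varepsilon$, a cusped geodesic joining them meets a fixed ball. By (F3), this happens for finitely many cosets $gH$.

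The frontier of $gW$ is at uniformly bounded word distance from $gH$, and finitely many frontiers meet any finite set. By (F2), the diameters of the frontiers therefore tend to zero. Finally, if a wall separates $1$ from $x$, a word geodesic from $1$ to $x$ meets the frontier at some $y$. By (F2), $\hat d(x,y)$ is small when $|y|$ is large. ∎

### 5.2. Walls near a parabolic point

Fix a parabolic point $p$. Choose representatives for $G_p\backslash\Gamma$, including $1$, in a compact set missing $p$. Define $\pi:\Gamma\to G_p\subset E_p$ by $\pi(xk)=x$, where $k$ is a representative.

By (F1), a set $Y\subset\Gamma$ has bounded image under $\pi$ if and only if $p\notin\overline Y$. Other choices change $\pi$ by a bounded amount. Also, if $\overline Y$ and $\overline{Y'}$ share a point other than $p$, then the distance from $\pi(Y)$ to $\pi(Y')$ is uniformly bounded.

For a wall $W$, let $A_p(W)\subset E_p$ be the span of $G_p\cap\operatorname{Stab}W$.

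**Lemma 5.2.** *For any wall system there are a constant $C$ and affine subspaces $L_W\subset E_p$, parallel to $A_p(W)$ and depending $G_p$-equivariantly on $W$, with the following properties.*

1. *The walls with $A_p(W)\ne0$ form finitely many $G_p$-orbits.*
2. *If $O$ is a component of the complement of the closed $C$-neighborhood of $L_W$, then $\pi^{-1}(O)$ lies in one side of $W$.*
3. *The preimage of the $C$-ball about any point of $L_W$ meets both sides of $W$.*

*Proof.* Let $B\subset G_p$ consist of $0$, a basis, and the negatives of the basis vectors. Let $Z_W$ be the set of $x\in G_p$ such that $\pi^{-1}(x+B)$ meets both sides of $W$. The preimage of each component of $G_p\setminus Z_W$ in the lattice graph lies in one side. In particular $Z_W\ne\emptyset$.

The closure of $\pi^{-1}(B)$ is at some distance $2\varepsilon>0$ from $p$. By Lemma 5.1, all but finitely many walls with $0\in Z_W$ have a side of diameter less than $\varepsilon$. This side stays $\varepsilon$-far from $p$, so $Z_W$ lies in a fixed ball, say of radius $C_0$.

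Translating, we see that the walls for which $Z_W$ has Euclidean diameter greater than $2C_0$ form finitely many $G_p$-orbits. For each such wall the set $\{x^{-1}W:x\in Z_W\}$ is finite. So $Z_W$ is a finite union of cosets of $G_p\cap\operatorname{Stab}W$. For all other walls $A_p(W)=0$.

In both cases $Z_W$ is at uniformly bounded Hausdorff distance from a translate $L_W$ of $A_p(W)$. The assertions follow. ∎

Call $W$ and its sides *essential at $p$* if $L_W$ is a hyperplane and the two components in part 2 correspond to different sides. An essential half-space $\mathfrak h$ has a *direction* $\psi$, which is a unit covector, and a *height* $t(\mathfrak h)=\psi(L_W)$, such that
$$\{\psi\circ\pi>t(\mathfrak h)+C\}\subset\mathfrak h\subset\{\psi\circ\pi\ge t(\mathfrak h)-C\}.\tag{5.1}$$

We record some immediate consequences. There are finitely many essential directions. Essential walls with nonparallel hyperplanes cross. For a fixed direction, the heights are coarsely dense in $\mathbb R$, and boundedly many half-spaces have height in any unit interval. For half-spaces of the same direction, $t(\mathfrak k)>t(\mathfrak h)+2C$ implies $\mathfrak h\prec\mathfrak k$. Hence $\mathfrak h\preceq\mathfrak k$ implies $t(\mathfrak k)\ge t(\mathfrak h)-2C$.

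### 5.3. Walls with a prescribed direction

**Lemma 5.3.** *Let $p$ be parabolic and let $\phi\in E_p^*$ be rational and nonzero. There is a wall $W$, essential at $p$, with $A_p(W)=\ker\phi$ and the following property. For every parabolic $q$, the space $A_q(W)$ is $0$, $E_q$, or $g(\ker\phi)$ for some $g$ with $gp=q$.*

*Proof.* Use the notation of (F5), with $P_1=G_p$. The generating set of $G$ contains generators of each $P_i$. Fix a finite presentation on this generating set. Put $\kappa=4\delta+10$. Choose $D\ge4\kappa$ larger than the lengths of the relators, and then choose $L$ large in terms of $\delta$ and $D$. Take
$$N_1=k(P_1\cap\ker\phi),\qquad N_i=kP_i\quad(i>1),$$
with $k$ so large and divisible that all conclusions of (F5) hold.

*Step 1: a partition of $\bar G$.* The group $\bar P_1=P_1/N_1$ is two-ended. A finite-index subgroup of $\bar G$ acts freely and cocompactly on a CAT(0) cube complex, and it contains an infinite-order element of $\bar P_1$. After subdivision this element has a combinatorial axis [Ha]. By finite dimensionality, one of its powers maps some half-space properly into itself.

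Pull this half-space back by a map from $\bar G$ to the vertex set that is equivariant for the finite-index subgroup. We get a partition $\bar W$ of $\bar G$ separating the two ends of $\bar P_1$. The hyperplane stabilizer $\bar H$ is undistorted, preserves $\bar W$, and has finitely many orbits on $\operatorname{Fr}\bar W$.

Let $\bar J$ be the union of all geodesics in $\bar X$ joining points of $\operatorname{Fr}\bar W$, and put $\bar J_0=\bar J\cap\bar G$. By (F3) for $\bar G$, the set $\bar J_0$ consists of finitely many $\bar H$-orbits. Horoballs over finite peripheral subgroups do not affect this, since these geodesics enter them only to bounded depth.

Let $\bar Y$ be the set of vertices on all vertical rays issuing from $\bar J_0$. Two vertices of a horoball are joined by a geodesic consisting of at most two vertical segments and at most three horizontal edges. Every other geodesic between them is within Hausdorff distance $4$ of this one [GM1, Lemma 3.10]. Hence $\bar J$ lies within distance $7$ of $\bar Y$. The union of $\bar J$ and the rays is $4\delta$-quasiconvex. So $\bar Y$ is $\kappa$-quasiconvex, with $\kappa$ independent of the filling.

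*Step 2: lifting.* Let $\widetilde Y\subset X$ be the preimage of $\bar Y$. Any $x,y\in\widetilde Y$ at distance at most $L$ are joined by a geodesic within distance $\kappa$ of $\widetilde Y$. If $x$ has depth greater than $L$, use the horoball geodesic just described. Otherwise a geodesic from $x$ to $y$ projects to a geodesic of $\bar X$, by (F5), and we use the quasiconvexity of $\bar Y$.

Divide $\widetilde Y$ into *components* by joining points at distance at most $D$. Consider a chain $x_0,\dots,x_r$ of such steps, with $r$ minimal for its endpoints. Subdividing the geodesics above into pieces of length at most $D/2$ shows that
$$|i-j|\le 2d_X(x_i,x_j)/D+1\qquad\text{whenever }|i-j|\le L/D.$$
So the chain is a local quasigeodesic, with constants depending only on $D$. For $L$ large it is a global quasigeodesic with uniform constants. Hence each component is quasiconvex.

Vertical rays in one horoball eventually come within distance $1$ of each other. So all rays of $\widetilde Y$ in a given horoball lie in one component. Let $Y$ be the component containing the rays in the horoball over $P_1$. Such rays exist, because $\operatorname{Fr}\bar W$ meets $\bar P_1$.

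Let $H$ be the stabilizer of $Y$ in $\theta^{-1}(\bar H)$. The latter group permutes the components, so $H$ has finitely many orbits on $Y\cap G$. Since $Y$ is quasiconvex and consists of vertical rays, $H$ is relatively quasiconvex by (F3).

*Step 3: the wall.* Mark the edges of the Cayley graph of $G$ that have endpoints in $Y$ and project to edges joining the two sides of $\bar W$. In a relator loop, an even number of edges project to edges joining the two sides, and their endpoints all lie in one component. So every loop contains an even number of marked edges.

The marked edges are therefore exactly the edges joining the two sides of a partition of $G$. This partition is $H$-invariant, with finitely many $H$-orbits in its frontier. On $P_1$ it agrees with the pullback of $\bar W$. Pulling it back by a $G$-equivariant retraction $\Gamma\to G$ gives a wall $W$.

The elements of $P_1$ with $\phi\gg0$ and those with $\phi\ll0$ lie on opposite sides of $W$. Hence $A_p(W)\subset\ker\phi$. By Lemma 5.2(2), equality holds and $W$ is essential.

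Finally, let $G_q=gP_ig^{-1}$ with $g\in G$, and suppose $A_q(W)\ne0$. Then $H\cap G_q$ is infinite, so geodesics between points of $Y$ go arbitrarily deep into the horoball over $gP_i$. Thus $Y$ contains a vertical ray in this horoball. The group $gN_ig^{-1}\le\ker\theta$ permutes the rays of $\widetilde Y$ in the horoball, so it lies in $H$. This gives the last assertion. ∎

### 5.4. The wall system we use

Fix representatives for the orbits of parabolic points. For each representative $p$, choose a $\Gamma_p$-invariant simplex in $E_p^*$ with rational vertices and with $0$ in its interior. To obtain one, translate an invariant simplex so that its barycenter is $0$. Then perturb one vertex in each orbit within the fixed space of its stabilizer, which is rational, and extend equivariantly. The unit covectors pointing to the vertices are the *vertex directions*.

The group $G$ acts freely and cocompactly on a CAT(0) cube complex. Pull back its hyperplanes by a $G$-equivariant map from $\Gamma$ to the vertex set. Discard the trivial partitions and add all $\Gamma$-translates. Hyperplane stabilizers are undistorted, so this is a wall system $\mathcal W_0$. It has the following property.

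- **(W1)** Every sequence tending to infinity in $\Gamma$ has a subsequence for which infinitely many half-spaces miss $1$ and contain all but finitely many terms.

Indeed, combinatorial geodesics from the image of $1$ to the images of the terms subconverge to a ray. The ray crosses infinitely many hyperplanes, and each wall arises from only finitely many hyperplanes.

For each representative $p$, apply Lemma 5.3 to the vertices of the chosen simplex. Apply it also to a rational basis of the annihilator of each of the finitely many spaces $A_p(W)+A_p(W')$, with $W,W'\in\mathcal W_0$. Let $\mathcal W$ consist of $\mathcal W_0$ and the orbits of these new walls. Then (W1) still holds, and in addition:

- **(W2)** Every vertex direction is an essential direction.
- **(W3)** For all $W,W'\in\mathcal W$ and all parabolic $p$, the annihilator of $A_p(W)+A_p(W')$ is spanned by essential directions at $p$.

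For (W3), note that if $W$ is a new wall, then $A_p(W)$ is $0$, $E_p$, or the kernel of an essential direction. The space $0$ also occurs for $\mathcal W_0$; in any case we may include it in the finite list above.

From now on all walls belong to $\mathcal W$.

**Proposition 5.4.** *There is $D_0$ such that any two walls at distance greater than $D_0$ have sides $\mathfrak h,\mathfrak h'$ with $\mathfrak h\prec\mathfrak k\prec\mathfrak h'$ for some half-space $\mathfrak k$.*

*Proof.* Otherwise there are counterexamples $(W,W_n)$, with $W$ fixed and with distance tending to infinity. Translating by $H=\operatorname{Stab}W$, we may choose $y_n\in\operatorname{Fr}W_n$ with $|hy_n|\ge|y_n|$ for all $h\in H$.

If $\hat d(h,hy_n)\ge\varepsilon$, then (F2) gives $|y_n|\ge|h|+|hy_n|-2r$, so $|h|\le2r$. Thus
$$\hat d(h,hy_n)\to0\quad\text{as }h\to\infty\text{ in }H,\text{ uniformly in }n.\tag{5.2}$$
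Let $\mathfrak h_n$ be the side of $W_n$ missing $1$. By Lemma 5.1, we may assume that $\mathfrak h_n\cup\operatorname{Fr}W_n$ shrinks to a point $p\in\partial\Gamma$.

*Case 1: $p$ is conical.* Take $g_k$ as in (F1). Say that a wall *passes through $p$* if both of its sides accumulate at $p$. For large $k$, both sides of the $g_k$-translate of such a wall have diameter greater than $\hat d(p',p'')/2$. By Lemma 5.1 these translates lie in a fixed finite set. So only finitely many walls pass through $p$.

Suppose $W$ passes through $p$. Then $g_kW$ is constant along a subsequence, and after reindexing $h_k=g_1^{-1}g_k$ lies in $H$. The sequences $h_k$ and $h_kp$ have different limits. Since $y_n\to p$, this contradicts (5.2). So one side $\mathfrak h$ of $W$ contains all elements of $\Gamma$ near $p$.

By (W1), infinitely many half-spaces miss $1$ and accumulate at $p$. Their diameters tend to zero. So one of them, $\mathfrak k$, is properly contained in $\mathfrak h$ and has $p\notin\overline{\mathfrak k^*}$. Then $\mathfrak h\prec\mathfrak k\prec\mathfrak h_n$ for large $n$, a contradiction.

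*Case 2: $p$ is parabolic.* Suppose that the distance from $L_W$ to $L_{W_n}$ is bounded along a subsequence. Choose $h_n\in H\cap G_p$ such that $L_{h_nW_n}$ meets a fixed ball. By Lemma 5.2(3), both sides of $h_nW_n$ meet a fixed compact set $K$ missing $p$. Since $\mathfrak h_n$ shrinks to $p$, the $h_n$ tend to infinity, and hence to $p$.

The walls $h_nW_n$ leave every finite set, because their distance from $W$ tends to infinity. By Lemma 5.1, the points $h_ny_n$ accumulate only in $K$. This contradicts (5.2).

So the distance from $L_W$ to $L_{W_n}$ tends to infinity. Pass to a subsequence with $A_p(W_n)$ constant. By (W3), along a further subsequence, some essential direction $\psi$ is constant on $L_W$ and on each $L_{W_n}$, with $\psi(L_{W_n})-\psi(L_W)\to+\infty$.

For large $n$ there are many half-spaces $\mathfrak k$ of direction $\psi$ with
$$\psi(L_W)+2C<t(\mathfrak k)<\psi(L_{W_n})-2C.$$
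By (5.1) and Lemma 5.2(2), such a $\mathfrak k$ lies in one side of $W$, and $\mathfrak k^*$ lies in one side of $W_n$. This is again a contradiction. ∎

## 6. The representation

### 6.1. Labels and the matrix

For each representative $p$ and each vertex direction $\psi$, choose an essential half-space $\mathfrak h_\psi$ of direction $\psi$. Choose $y_\psi\in G_p$ with $\psi(y_\psi)$ so large that
$$\mathfrak h_\psi\prec y_\psi\mathfrak h_\psi,\qquad\overline{\mathfrak h_\psi^*}\cap\overline{y_\psi\mathfrak h_\psi}=\{p\}.$$
This is possible by (5.1) and the properties of $\pi$. Call an ordered pair of walls *heavy* if it is a $\Gamma$-translate of the pair of walls of some $(\mathfrak h_\psi,y_\psi\mathfrak h_\psi)$.

**(H)** *Suppose $\mathfrak k\prec\mathfrak k'$ are essential at a representative $p$, with the same direction, and their walls form a heavy pair. Then this direction is a vertex direction.*

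Indeed, $(\mathfrak k,\mathfrak k')=g(\mathfrak h_\psi,y_\psi\mathfrak h_\psi)$ for a vertex direction $\psi$ at some representative $q$. Both $\mathfrak k^*$ and $\mathfrak k'$ accumulate at $p$, so $gq=p$. Hence $q=p$ and $g\in\Gamma_p$, and $\Gamma_p$ permutes the vertex directions.

Let $C$ be a constant for Lemma 5.2 valid at all representatives. We now make four choices, in order.

1. Choose $r_0>0$ such that, at each representative, the convex hull of the covectors $\psi/\psi(y_\psi)$ contains the $r_0$-ball about $0$.
2. Put $R=2C+2/r_0$.
3. Choose $D_1\ge D_0$ bounding the distance between the walls of every heavy pair. Require it also to bound the distance between the walls of any two essential half-spaces at a representative that have the same direction and heights differing by at most $R$. Only finitely many orbits of pairs are involved.
4. Choose a finite-index normal subgroup $\Gamma_0$ as follows. Put $S=\Gamma_0\backslash\mathcal W$, and call the image of a wall in $S$ its *label*. We require:

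**(L)** *Two ordered pairs of walls, each at distance at most $D_1$, that have the same labels lie in the same $\Gamma$-orbit.*

Such a $\Gamma_0$ exists. There are finitely many orbits of these pairs. Two distinct orbits that could share labels have representatives $(W,W')$ and $(W,gW')$, with $g\notin\operatorname{Stab}W\cdot\operatorname{Stab}W'$. They share labels only if $g\in\Gamma_0\cdot\operatorname{Stab}W\cdot\operatorname{Stab}W'$. By (F4), we can choose $\Gamma_0$ to exclude this.

For an integer $\tau>3$, to be chosen last, define
$$a_{st}=\begin{cases}-2&\text{if }s=t,\\ 0&\text{if }(s,t)\text{ labels a crossing pair},\\ \tau&\text{if }(s,t)\text{ labels a heavy pair},\\ 3&\text{otherwise.}\end{cases}$$
By Proposition 5.4, crossing pairs and pairs $\mathfrak h\lessdot\mathfrak k$ are at distance at most $D_0$. So (L), which includes the pairs $(W,W)$, shows that the first three cases are mutually exclusive. It also shows that pairs $\mathfrak h\lessdot\mathfrak k$ have entry at least $3$. The matrix satisfies the assumptions of Section 4 and is invariant under the action of $\Gamma$ on $S$.

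### 6.2. Definition of $\rho$

As in Sageev's construction, an *orientation* is a set $o$ containing exactly one side of each wall, such that any two members intersect and all but finitely many members contain $1$. We identify $g\in\Gamma$ with the set of half-spaces containing $g$.

Put $I(o,o')=o'\setminus o$. This is a finite, order-convex set of half-spaces in which incomparable members cross. So it is a heap. Write $M(o,o')$ for its matrix. Then
$$M(o,o')M(o',o'')=M(o,o'').\tag{6.1}$$
To see this, note that $J=I(o,o')\cap I(o,o'')$ is an initial segment of both heaps. Let $J'$ and $J''$ be its complements in them. Then $I(o',o'')$ consists of the initial segment $\{\mathfrak h^*:\mathfrak h\in J'\}$, whose matrix is $M_{J'}^{-1}$, and the final segment $J''$. This proves (6.1).

Let $Q_g$ be the permutation matrix that fixes $v$ and sends $e_s$ to $e_{gs}$. Then $Q_gM(o,o')Q_g^{-1}=M(go,go')$. So
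$$\rho(g)=M(1,g)\,Q_g$$
defines a representation $\Gamma\to\mathrm{GL}_{|S|+1}(\mathbb Z)$, and $\|\rho(g^{-1}h)\|=\|M(g,h)\|$.

### 6.3. Conditions (C1)–(C3)

By (W1), $|I(1,g)|\to\infty$ as $g\to\infty$. So Proposition 4.1(1) gives (C1).

Suppose $\hat d(g,h)\ge\varepsilon$, and put
$$I^-=\{\mathfrak h\in I(g,1):\operatorname{diam}\mathfrak h^*<\varepsilon/2\},\qquad I^+=\{\mathfrak k\in I(1,h):\operatorname{diam}\mathfrak k<\varepsilon/2\}.$$
For $\mathfrak h\in I^-$ and $\mathfrak k\in I^+$, the sets $\mathfrak h^*\ni g$ and $\mathfrak k\ni h$ are disjoint and both miss $1$. So $\mathfrak h\prec\mathfrak k$, and both belong to $I(g,h)$.

The set $I^-$ is an initial segment of $I(g,1)$, and $I^+$ is a final segment of $I(1,h)$. By Lemma 5.1, their complements in these heaps have size bounded in terms of $\varepsilon$. Since $I(g,h)\subset I(g,1)\cup I(1,h)$, they determine an $N$-cut of $I(g,h)$, with $N=N(\varepsilon)$. Proposition 4.1(2) gives (C2).

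Now let $h_n$ tend to a conical point, and take $g_k$ as in (F1). For a fixed $\varepsilon$, all large $k$, and then all large $n$, we have $\hat d(g_k,g_kh_n)\ge\varepsilon$. Translate the resulting cut of $I(g_k,g_kh_n)$ by $g_k^{-1}$. This gives an $N$-cut of $I(1,h_n)$ with
$$|I(g_k,1)|-N\le|I^-|\le|I(g_k,1)|.$$
Proposition 4.1(4) gives (C3).

### 6.4. Condition (C4)

It suffices to treat a representative $p$, and to compute the weights on a finite-index subgroup $P$ of $G_p$. By Lemma 5.2(1), we can choose $P\le\Gamma_0$ such that $P\cap A_p(W)$ preserves both sides of $W$, for every wall $W$.

*Step 1: splitting by directions.* We define an orientation $o$. If $W$ is essential at $p$, or if $A_p(W)=E_p$, choose the side containing $1$. Otherwise choose the *large side*, which contains the preimage of the complement of the $C$-neighborhood of $L_W$.

Every chosen side contains all points of $P$ in some open half-space of $E_p$. So it meets every large side, and any two chosen sides intersect. If a large side misses $1$, then $L_W$ passes within $C$ of $0$. By Lemma 5.2(3), this side then meets a fixed compact set missing $p$. It also accumulates at $p$. By Lemma 5.1, there are finitely many such sides. So $o$ is an orientation.

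For $x\in P$, equation (6.1) gives
$$\rho(x)=M(1,o)\,M(o,xo)\,M(1,o)^{-1}.$$
The heap $I(o,xo)$ consists of the members of $I(1,x)$ that are essential at $p$. Let $I_\psi(x)$ consist of those with direction $\pm\psi$, and let $M_\psi(x)$ be its matrix. Nonparallel essential walls cross, so $M(o,xo)$ is the commuting product of the $M_\psi(x)$, with one factor for each pair $\pm\psi$. The proof of (6.1) shows that $M_\psi$ is a representation of $P$. It is trivial on $P\cap\ker\psi$, so its weights are multiples of $\psi$.

Let $V_\psi$ be spanned by the $e_s$ for which $s$ labels an essential wall of direction $\pm\psi$. These label sets are disjoint for different pairs $\pm\psi$. The representation $M_\psi$ preserves $V_\psi$. It acts trivially on $V/V_\psi$ and on the other spaces $V_{\psi'}$. So the nonzero weights of $\rho|_P$ are, with multiplicity, the nonzero weights of the various $M_\psi$.

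Fix an essential direction $\psi$ and an element $x\in P$ with $\psi(x)>2C$. Define $\lambda(\psi)\ge0$ by requiring that the spectral radius of $M_\psi(x)$ be $e^{\lambda(\psi)\psi(x)}$. Then $\lambda(\psi)\psi$ is the outermost weight on the ray through $\psi$.

By (5.1), the members of $I_\psi(x^n)$ have direction $\psi$ and heights in $[-C,n\psi(x)+C]$. They include all half-spaces of direction $\psi$ with heights in $(C,n\psi(x)-C)$.

*Step 2: the outermost weights are simple.* For $0<k<n$, let $I^-$ consist of the members of $I_\psi(x^n)$ that contain $\{\psi\circ\pi\ge k\psi(x)\}$. Let $I^+$ consist of those contained in $\{\psi\circ\pi>k\psi(x)\}$. The remaining members have height within $C$ of $k\psi(x)$. So this is an $N$-cut, with $N$ independent of $k$ and $n$.

By Proposition 4.1(4), any limit $T$ of $M_\psi(x)^n/\|M_\psi(x)^n\|$ has rank one. Proposition 4.1(2), applied to the middle cut of $I_\psi(x^{2n})$, gives
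$$\|M_\psi(x)^{2n}\|\ge c\|M_\psi(x)^n\|^2.$$
So $T^2\ne0$, and $T$ has exactly one nonzero eigenvalue, counted with multiplicity. By continuity of eigenvalues, $M_\psi(x)$ has exactly one eigenvalue of maximal modulus. Thus $\lambda(\psi)\psi$ has multiplicity one as a weight of $M_\psi$.

*Step 3: the vertex directions dominate.* If $\psi$ is a vertex direction, consecutive members of the chain $(y_\psi^j\mathfrak h_\psi)_j$ form heavy pairs. Proposition 4.1(3) gives
$$\lambda(\psi)\ge\frac{\log(\tau-2)}{\psi(y_\psi)}.$$
So the weights $\lambda(\psi)\psi$, for the vertex directions $\psi$, are the vertices of a simplex $\Delta$ that contains the ball of radius $r_0\log(\tau-2)$ about $0$.

Suppose $\psi$ is not a vertex direction, and consider a chain in $I_\psi(x^n)$. A step with matrix entry $\tau$ increases the height by more than $R$. Otherwise its walls would be at distance at most $D_1$, and they would form a heavy pair by (L), contrary to (H). Between two such steps the height drops by at most $2C$. So the number of such steps is at most
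$$h=\frac{n\psi(x)+2C}{R-2C}.$$

Also $|I_\psi(x^n)|\le C_1(n\psi(x)+1)$, with $C_1$ independent of $\tau$. A heap $I$ has at most $2^{|I|}$ chains, and the matrix entries other than $\tau$ have absolute value at most $3$. By (4.1),
$$\|M_\psi(x^n)\|\le C_\tau\,6^{|I_\psi(x^n)|}\,\tau^{h}.$$
Letting $n\to\infty$ gives
$$\lambda(\psi)\le C_1\log6+\tfrac12r_0\log\tau.$$

Choose $\tau$ so large that the right side is less than $r_0\log(\tau-2)$ at every representative. Then all weights other than the vertices of $\Delta$ lie in its interior. This proves (C4).

By Proposition 3.1, $\rho$ is convex cocompact.

## 7. Proofs of the theorems

For the obstructions we use the centralizer theorem of Islam and Zimmer.

**Theorem 7.1** ([IZ, Theorem 4.1 and Corollary 4.4]). *Let $\Lambda\le\operatorname{Aut}(\Omega)$ be convex cocompact. Let $A\le\Lambda$ be infinite and abelian, with centralizer $Z$. Let $V_A$ be the span of the fixed points of $A$ in the closure of the convex core. Then $\Omega\cap\mathbb P(V_A)$ is nonempty and $Z$ acts cocompactly on it. In particular, $Z$ is virtually the fundamental group of a closed aspherical manifold of dimension $\dim V_A-1$.*

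*Moreover, $V_A=\bigoplus_{j=1}^mV_j$, where $A$ acts by scalars on each $V_j$, and $\Omega\cap\mathbb P(V_A)$ is the relative interior of the convex hull of properly convex domains $F_j\subset\mathbb P(V_j)$.*

### Proof of Theorem B

Suppose the peripheral subgroups are simplicial. If $\Gamma$ is not virtually abelian, Section 6 gives the representation.

If $\Gamma$ is virtually $\mathbb Z^n$, then it is itself simplicial. It acts properly and cocompactly on $\mathbb R^n$ by affine maps, with linear part given by conjugation. Let $\phi_0,\dots,\phi_n$ be the vertices of an invariant simplex in the dual space. The map
$$x\mapsto[e^{\phi_0(x)}:\dots:e^{\phi_n(x)}]$$
conjugates this action to a proper cocompact projective action on an open simplex.

Conversely, let $\rho$ be convex cocompact. Let $P$ be a peripheral subgroup with a normal finite-index subgroup $A\cong\mathbb Z^n$, where $n\ge2$. Since $\ker\rho$ is finite, an element whose image centralizes $\rho(A)$ commensurates $A$, and so it lies in $P$. Theorem 7.1, applied to $\rho(A)$, therefore gives $\dim V_A=n+1$.

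Let $\omega_j(a)$ be the logarithm of the modulus of the scalar by which $a\in A$ acts on $V_j$, normalized so that $\sum_j\omega_j=0$. Since $A$ acts properly, the $m\le n+1$ forms $\omega_j$ span $\mathrm{Hom}(A,\mathbb R)$. Hence $m=n+1$ and they are the vertices of a simplex. The group $P$ normalizes $A$ and preserves $V_A$, so it permutes them. Thus $P$ is simplicial. ∎

### Proof of Theorem A

*All pieces hyperbolic.* The group $\pi_1M$ is hyperbolic relative to the fundamental groups of the boundary tori and of the decomposing tori and Klein bottles; see [D] and [IZ, Proposition 7.1]. These groups are simplicial. For the Klein bottle group, the conjugation action is by a reflection, which preserves an isosceles triangle.

The group $\pi_1M$ is also virtually compact special. This is due to Agol [A] for closed hyperbolic manifolds and to Wise [Wi] for cusped ones. In the non-geometric case it is Tidmore's theorem [T]. His hypothesis that $M$ be chargeless concerns only Seifert blocks not adjacent to a hyperbolic block, and here there are none. So Theorem B applies.

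*Other manifolds with boundary.* The groups in case 4 are virtually abelian and simplicial, so they are convex cocompact. Any remaining manifold with nonempty boundary has a Seifert piece over a hyperbolic orbifold with boundary. We argue as in [IZ, Proposition 5.3]. The centralizer of a regular fiber has finite index in the group of that piece [AFW, §2.5]. So it is virtually the product of $\mathbb Z$ and a nonabelian free group, and it is not virtually the group of a closed aspherical manifold. Since $\pi_1M$ is torsion-free, a convex cocompact representation would be faithful, contradicting Theorem 7.1.

*Other closed manifolds.* By [IZ, Theorem 1.3], only the geometries $\mathbb R^3$ and $\mathbb H^2\times\mathbb R$ remain.

The holonomy group of a closed orientable Euclidean 3-manifold is trivial, $\mathbb Z/2$, $\mathbb Z/3$, $\mathbb Z/4$, $\mathbb Z/6$ or $(\mathbb Z/2)^2$. A finite subgroup of $\mathrm{SO}(3)$ preserves a tetrahedron if and only if it is isomorphic to a subgroup of the alternating group $A_4$. So Theorem B excludes exactly $\mathbb Z/4$ and $\mathbb Z/6$.

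Finally, let $\pi_1M\le\operatorname{Isom}(\mathbb H^2)\times\operatorname{Isom}(\mathbb R)$. It contains a nontrivial translation $h$ of the $\mathbb R$ factor. Its center is nontrivial exactly when no element reverses that factor. In this case $\pi_1M$ is a cocompact lattice in $\mathrm O^+(2,1)\times\mathbb R$. This Lie group acts properly and transitively on the cone over a disc in $\mathbb P(\mathbb R^4)$, by $(g,t)\mapsto[g\oplus e^t]$. So $\pi_1M$ is convex cocompact.

Suppose instead that $ghg^{-1}=h^{-1}$ for some $g$, and that $\rho$ is convex cocompact. Apply Theorem 7.1 to $A=\langle\rho(h)\rangle$. The centralizer has index two, so $\dim V_A=4$. The eigenvalues of $\rho(h)$ on $V_A$ do not all have the same modulus, and $\rho(g)$ exchanges the subspaces belonging to the largest and the smallest modulus. Hence every $V_j$ has dimension at most two. Then $\Omega\cap\mathbb P(V_A)$ is a tetrahedron, whose automorphism group is virtually abelian. This is impossible, since $\pi_1M$ acts properly on it and contains a nonabelian free group. ∎
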